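# Dyson's theorem for algebraic points and its exceptional curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a finite subset of a product of smooth projective curves over $\overline{\mathbb Q}$. We study the algebraic points, of arbitrary degree, whose coordinates approximate $Z$ simultaneously at an arbitrary set of places. For two curves we prove that, beyond Dyson's threshold, the points of large height lie on finitely many curves of bounded bidegree. The constants are effective, and the bound for the ratio of the two heights is asymptotically attained. For any number of curves and any exponents we identify the exceptional set: up to an arbitrarily small change of the exponents, it is the Zariski closure of the curves satisfying the geometric analogue of the inequalities.

*2020 Mathematics Subject Classification.* 11J68, 11G50, 14G40.

## 1 Introduction

Thue's method rests on an effective statement: two sufficiently good approximations cannot have very different heights. For an algebraic number of degree $n$, Dyson [Dy] and Gelfond showed that any exponent above $\sqrt{2n}$ is sufficient. Bombieri [B] made this explicit over number fields, and Maculan [Ma] gave a version for several approximations.

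Gasbarri [Ga] extended the principle to two arbitrary curves. His main theorem concerns $K$-rational points $P_1,P_2$ approximating divisors $D_1,D_2$ with exponents $\vartheta_1\vartheta_2\ge 2n+\epsilon$. It has the form
$$h(P_1)\ge R_1T(D_1)T(D_2)\ \Longrightarrow\ h(P_2)\le R_2T(D_1)T(D_2)\,h(P_1),$$
where $T(D)$ grows at least linearly with the height of $D$.

For points of bounded degree, an effective form of Vojta's conjecture has recently been announced [OA]. We do not use it. Our statements hold for all algebraic points, and involve neither their degree, nor their discriminant, nor the set of places.

Let $X=X_1\times\dots\times X_m$ be a product of smooth projective curves over $\overline{\mathbb Q}$, of genera $g_i$. Let $Z\subset X$ be a set of $n$ points, with projections $D_i\subset X_i$. Let $h$ denote heights of degree one, and $\lambda_v$ the Weil functions of §2. Put
$$H_i=1+\max_{a\in D_i}h(a),\qquad \chi_i=2g_i-2+|D_i|.$$
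Given $\vartheta\in\mathbb R_{>0}^m$, we call $P\in X(\overline{\mathbb Q})$, with $P_i\notin D_i$, a *$\vartheta$-approximation* if
$$\lambda_v(P_i,z_{v,i})\ge\varphi(v)\,\vartheta_i\,h(P_i)\qquad(v\in S,\ 1\le i\le m)$$
for some finite set $S$ of places of some number field, some points $z_v\in Z$, and some weights $\varphi(v)\ge0$ of sum $1$.

**1.1 Theorem.** *Let $m=2$, $0<\epsilon\le1$ and $\vartheta_1\vartheta_2\ge2n+\epsilon$. There is an effective constant $R$, depending only on $X_1,X_2,n$, such that every $\vartheta$-approximation with $h(P_i)\ge R\epsilon^{-3}H_i$ for $i=1,2$ satisfies*
$$h(P_2)\le\frac{2n\chi_1}{\epsilon}\,h(P_1).$$
*All these points lie on finitely many curves, none of them a fibre, of degree at most $2n\chi_2/\epsilon$ over $X_1$ and at most $2n\chi_1/\epsilon$ over $X_2$.*

Thus the bound for the ratio no longer depends on the heights of the targets, and the two points satisfy an algebraic relation from a finite list. The main theorem, stated in §2, is a sharp inequality which needs no weights $\varphi$.

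Now let $m$ be arbitrary. Call an irreducible curve $C\subset X$ *dominant* if no projection $C\to X_i$ is constant. Let $c_i$ be the degree of this projection, and $e_i(p)$ its ramification index at a point $p$ of the normalization. We call $C$ *$\vartheta$-exceptional* if
$$\Phi(C):=\sum_{p\text{ above }Z}\ \min_i\frac{e_i(p)}{\vartheta_ic_i}>1 .$$
Let $\mathcal E(\vartheta)$ be the Zariski closure of the union of these curves, and put
$$V(\vartheta)=\inf_{\alpha_i>0,\ \sum\alpha_i=1}\operatorname{vol}\Big\{u\in[0,1]^m:\sum\alpha_i\vartheta_iu_i\le1\Big\}.$$

**1.2 Theorem.** *Let $m$, $Z$ and $\vartheta$ be arbitrary.*

*(a) On a $\vartheta$-exceptional curve, every algebraic point of sufficiently large height is a $\vartheta$-approximation.*

*(b) For every $\epsilon>0$ there is $R$ such that every $(1+\epsilon)\vartheta$-approximation with $\min h(P_i)\ge R$ lies in $\mathcal E(\vartheta)$.*

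*(c) If $nV(\vartheta)<1$, then $\mathcal E(\vartheta)\ne X$.*

The condition in (c) is open, so we obtain:

**1.3 Corollary.** *If $nV(\vartheta)<1$, the $\vartheta$-approximations with $\min h(P_i)$ sufficiently large lie in a proper closed subset of $X$. This applies when $\vartheta_1\cdots\vartheta_m>nm^m/m!$. It also applies when all $\vartheta_i\ge2+\epsilon$ and $m$ is large in terms of $n$ and $\epsilon$.*

For the two examples take $\alpha_i=1/m$, and use the volume of a simplex and the law of large numbers. Since a product of infinite sets is dense, the corollary contains the theorems of Dyson and Roth.

Two extreme cases of the corollary are within reach of known methods. When all the heights are comparable, a Liouville argument gives non-density, as in [MR] and [GP]. When they are all widely separated, Roth's method excludes the points, as in [B] and [Ma]. Theorem 1.2 treats all ratios at once and identifies the exceptional set. Our proof does not make its constant $R$ effective. We also do not know whether the power $\epsilon^{-3}$ in 1.1 is best possible.

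Here is the idea of the proofs. An algebraic point of large height behaves like a curve, with heights in place of degrees and Weil functions in place of orders of contact; compare [Sz]. For $m=2$, Dyson's condition says that this "curve" has negative self-intersection on a blow-up of $X$. A Zariski decomposition then produces an actual negative curve through the point. Zariski decompositions were used for effective approximation in the plane by Nickel [Ni].

For larger $m$, Faltings' product theorem [Fa] places the point on a subvariety of small height, which may vary with the point. We differentiate the auxiliary section with respect to the parameters of that subvariety. Since these have small height, even derivatives of very high order cost little. The bookkeeping uses an ultrapower, in the spirit of [RR].

## 2 Statement of the main theorem and notations

Each $X_i$ is given with a projective embedding. We write $M_i$ for the $\mathbb Q$-line bundle $\mathcal O(1)/\deg X_i$ and for its pull-backs. Numerically, $M_i$ is a fibre of the $i$-th projection.

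The number field $K$ is a field of definition for the objects at hand, and is enlarged freely. For a place $v$, the absolute value $|\cdot|_v$ extends the usual one of $\mathbb Q$, $\|\cdot\|_v$ is the maximum norm, and $\mu_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For distinct $P,a\in X_i(K)$ put
$$h(P)=\frac1{\deg X_i}\sum_v\mu_v\log\|P\|_v,\qquad \lambda_v(P,a)=\mu_v\log^+\frac{\|P\|_v\|a\|_v}{\|P\wedge a\|_v}.$$
The product formula gives
$$\sum_v\lambda_v(P,a)\le(\deg X_i)\,(h(P)+h(a))+\log2.\tag{2.1}$$

We write $h_i=h(P_i)$. The height of a polynomial is the projective height of its coefficients. The symbol $2_v$ means $2$ at infinite places and $1$ at finite ones. The symbol $\kappa_v$ denotes numbers $\ge2_v$ which depend only on the place of $\mathbb Q$ below $v$ and are almost all equal to $1$. Like the constants $c$, they may change from line to line.

Let $m=2$. Given $P$, a finite set $S$ of places and points $z_v\in Z$, put $x_v=\lambda_v(P_1,z_{v,1})$, $y_v=\lambda_v(P_2,z_{v,2})$ and
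$$I(P)=\sum_{v,v'\in S,\ z_v=z_{v'}}\min(x_vy_{v'},\,x_{v'}y_v).$$
For a dominant curve $C$ put
$$I(C)=\sum_{p,p'}\min\big(e_1(p)e_2(p'),\,e_1(p')e_2(p)\big),$$
where $p,p'$ lie above the same point of $Z$. Both sums run over ordered pairs, including the diagonal ones.

**2.1 Theorem.** *There is an effective constant $R$, depending only on the embedded curves $X_1,X_2$ and on $n$, with the following property. Suppose that $\delta:=\max_iH_i/h_i\le1$ and*
$$\eta:=\frac{I(P)}{h_1h_2}-2-R\,\delta^{1/3}>0.$$
*Then:*

*(a) $\eta h_2\le\chi_1h_1$ and $\eta h_1\le\chi_2h_2$.*

*(b) $P$ lies on a dominant curve $C$ with $I(C)-C^2\ge\eta c_1c_2$. For given $Z$ and $\eta$ there are only finitely many such curves, and they satisfy $c_1\le\chi_2/\eta$ and $c_2\le\chi_1/\eta$.*

We show in §7 that (a) is asymptotically attained for every $X_1$. The theorem also yields the exact threshold for each $Z$. For a probability vector $\omega$ on $Z$, let $\omega^{(i)}$ be the largest mass of a fibre of $Z\to D_i$. Put
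$$\Theta=\min_\omega\ \max\Big\{\vartheta_1\omega^{(1)},\ \vartheta_2\omega^{(2)},\ \Big(\tfrac12\vartheta_1\vartheta_2\sum_z\omega_z^2\Big)^{1/2}\Big\}.$$

**2.2 Theorem.** *If $\Theta>1$, there is an effective $R$ such that the $\vartheta$-approximations with $h_i\ge RH_i$ lie on finitely many curves. If $\Theta<1$, there are infinitely many $\vartheta$-exceptional curves, defined over one number field and of one degree over $X_1$.*

**2.3 Remark.** In [Ga], $n$ is the maximum of the degrees $[L_iL_j:K]$, where the $L_i$ are the residue fields of the divisors. This is the right count when a single closed point of $D_1\times D_2$ of that degree is approached at all places. In general one must count all the geometric points approached, as we do. For example, take $K=\mathbb Q$, $D_i=0+\infty$, $S=\{2,\infty\}$, $\varphi=1/2$ and $\vartheta_i=3/2$. The points $(2^k,2^l)$ satisfy the inequalities with $l/k$ unbounded, although all $L_i=\mathbb Q$.

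## 3 Small sections

Let $U\subset\mathbb A^r$ be a smooth irreducible affine variety with an étale map $y:U\to\mathbb A^p$. We call $(U,y)$ a *chart*. For $x\in U(K)$ put $|x|_v=\max(1,\|x\|_v)$.

**3.1 Lemma.** *There are effective $c,\kappa_v$, depending only on the chart, such that the following holds with $\rho=\rho_v(x):=(\kappa_v|x|_v)^{-c}$. The map $s=y-y(x)$ has an analytic section $\gamma$ through $x$ on the polydisc $\|s\|_v<\rho$, and $\|\gamma(s)-x\|_v\le\|s\|_v/\rho$. Its image contains every $x'\in U$ with $\|x'-x\|_v<\rho^2$.*

*Proof.* Consider the Jacobian determinants of $y$ together with $r-p$ of the equations of $U$. They have no common zero on $U$. By the Nullstellensatz, one of them has absolute value at least $(\kappa_v|x|_v)^{-c}$ at $x$.

Multiply the corresponding system by the inverse Jacobian matrix. For $t=x'-x$ it takes the form $t=\Psi(s,t)$, where $\Psi$ consists of terms linear in $s$ and terms of degree at least two in $t$. Take for $\Lambda$ a sufficiently large power of $\kappa_v|x|_v$. For $\theta<1$ and $\|s\|_v\le\theta\Lambda^{-2}$, the map $\Psi(s,\cdot)$ is then a contraction of the ball $\|t\|_v\le\theta\Lambda^{-1}$.

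The fixed point is analytic in $s$. It satisfies all the equations of $U$, since it does so formally. Put $\rho=\Lambda^{-2}$. The bound on $\gamma$ is Schwarz's lemma, and the last assertion follows from the uniqueness of the fixed point. ∎

**3.2 Lemma.** *Let $(U,y)$ be a product of charts $(U_b,y_b)$. Let $F\ne0$ be a function on $U$, given by a polynomial $f$ of degree at most $N_b$ in the coordinates of $U_b$. Then $F$ divides, in $\mathcal O(U)$, a nonzero polynomial $G(y)$ of degree $O(N_b)$ in $y_b$, with $h(G)=O(h(f)+\sum N_b)$. The constants depend only on the charts.*

*Proof.* Choose a polynomial $g_b(y_b)\ne0$ whose products with the coordinates of $U_b$ are integral over $\overline{\mathbb Q}[y_b]$. Let $G$ be the norm of $F^*=F\prod g_b^{N_b}$ to $\overline{\mathbb Q}(y)$. Both $G$ and $G/F^*$ are integral over $\overline{\mathbb Q}[y]$. Hence the first is a polynomial and the second is regular on $U$.

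The equations of integral dependence bound every conjugate of $F^*$ by $\|f\|_v\prod(\kappa_v|y_b|_v)^{cN_b}$. This bounds the degrees of $G$. Cauchy's inequality on the unit polydisc bounds its coefficients. ∎

**3.3 Lemma (Siegel's lemma).** *Let $\mathcal W\subset K^M$ be defined by linear forms of height at most $T$. Let $\mathcal W'\subset\mathcal W$ have codimension at least $\alpha M>0$ in $\mathcal W$. Then some $f\in\mathcal W\setminus\mathcal W'$ satisfies*
$$h(f)\le\alpha^{-1}(T+\log M+\log|\operatorname{disc}K|).$$

*Proof.* By the Bombieri–Vaaler theorem [BG, §2.9], $\mathcal W$ has a basis whose heights have sum at most $M(T+\log M+\log|\operatorname{disc}K|)$. At least $\alpha M$ of its members lie outside $\mathcal W'$. ∎

For $d\in\mathbb Q_{>0}^m$ and $N$ large and divisible, put $\mathcal V(Nd)=H^0(X,N\sum d_iM_i)$. It has a basis of monomials in the homogeneous coordinates, which we use to define $\|f\|_v$ and $h(f)$. Its dimension is asymptotic to $N^m\prod d_i$.

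At any point of $X_i$, the space $H^0(X_i,Nd_iM_i)$ has a basis with distinct orders of vanishing in $[0,Nd_i]$. So a nonzero element of $\mathcal V(Nd)$ has, at every point, a nonzero Taylor coefficient of some order $k$ with all $k_i\le Nd_i$.

## 4 Index theorems

In 4.1–4.3 we take $m=2$. We consider surfaces $\pi:Y\to X$ obtained by repeatedly blowing up, above $Z$, crossing points of the reduced inverse image $\Delta$ of $(D_1\times X_2)\cup(X_1\times D_2)$. On such a surface
$$K_Y+\Delta\equiv\chi_1M_1+\chi_2M_2.$$

Let $s_1,s_2$ be local parameters of $X_1,X_2$ at $z\in Z$. For positive integers $x,y$, the ideal $(s_1^y,s_2^x)$ becomes invertible on a suitable $Y$. Let $E_z(x,y)$ be its divisor, and extend the definition to rational $x,y$ by homogeneity. This divisor has nonpositive degree on every curve contracted by $\pi$. With $\tilde C$ denoting the strict transform,
$$E_z(x,y)\cdot\tilde C=\sum_{p\text{ above }z}\min(ye_1(p),xe_2(p)),\qquad E_z(x,y)\cdot E_z(x',y')=-\min(xy',x'y).\tag{4.1}$$
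The second formula follows from the first, applied to the germ $s_1^{y'}=\theta s_2^{x'}$ with $\theta$ general.

The next lemma is a form of Dyson's lemma. The approach through singularities of curves is due to Viola [Vi]; for arbitrary genus see Vojta [Vo].

**4.1 Lemma.** *Every dominant curve satisfies*
$$-\tilde C^2\le I(C)-C^2\le\min(\chi_1c_1,\chi_2c_2).$$
*For each $\eta>0$, only finitely many satisfy $I(C)-C^2\ge\eta c_1c_2$.*

*Proof.* Further blow-ups can only decrease $\tilde C^2$. So we may assume that $E_z(e_1(p),e_2(p))$ is defined on $Y$ for every branch $p$ above a point $z\in Z$. This branch then meets just one exceptional curve, the one attached to the direction $(e_1(p),e_2(p))$, with multiplicity $\gcd(e_1(p),e_2(p))$. So does the general germ $s_1^{e_2(p)}=\theta s_2^{e_1(p)}$. Hence
$$\pi^*C=\tilde C+\sum_pE_z(e_1(p),e_2(p)),\qquad \tilde C^2=C^2-I(C).$$

Adjunction, and the Hurwitz formula for $C\to X_2$, give
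$$\tilde C^2+\chi_1c_1+\chi_2c_2=2p_a(\tilde C)-2+\Delta\cdot\tilde C\ge2g(C)-2+\#\{p\text{ above }D_2\}\ge\chi_2c_2.$$
Thus $-\tilde C^2\le\chi_1c_1$, and the other bound is symmetric.

The curves in the last assertion therefore have $c_1\le\chi_2/\eta$ and $c_2\le\chi_1/\eta$. Their ramification indices are bounded, so one surface $Y$ serves for all of them, and their strict transforms lie in finitely many numerical classes. A class of negative square contains at most one irreducible curve. ∎

Let $E$ be a nonempty sum of divisors $E_z(x,y)$, and let $d_1,d_2$ be positive rationals. Put $J=-E^2$, $L=d_1M_1+d_2M_2$ and $B=L-E$.

**4.2 Lemma.** *If a class $G$ satisfies $\gamma_i:=G\cdot M_i\ge0$ and $B\cdot G\le0$, then*
$$-G^2\ge\frac{B^2}{d_2^2}\gamma_1^2\qquad\text{and}\qquad-G^2\ge\frac{2B^2}{J}\gamma_1\gamma_2.$$

*Proof.* By the Hodge index theorem, the orthogonal complement of $M_1,M_2,E$ is negative definite. Hence $G^2\le2\gamma_1\gamma_2-(G\cdot E)^2/J$. Since $G\cdot E\ge t:=d_1\gamma_1+d_2\gamma_2\ge 0$, we get
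$$-G^2\ge\frac{t^2}J-2\gamma_1\gamma_2=\frac1J\Big(t-\frac{J\gamma_1}{d_2}\Big)^2+\frac{2d_1d_2-J}{d_2^2}\gamma_1^2.$$
This gives the first inequality. The second follows from $t^2\ge4d_1d_2\gamma_1\gamma_2$. ∎

**4.3 Proposition.** *Suppose that $B^2>0$ and $P_i\notin D_i$. Suppose also that, for some rational $\theta>0$, all sections of all multiples of $B+\theta L$ vanish at $P$. Then $P$ lies on a dominant curve with*
$$I(C)-C^2\ge\max\Big\{\frac{B^2}{d_2^2}c_1^2,\ \frac{2B^2}Jc_1c_2\Big\}.$$

*Proof.* The divisor $B$ is big, since $B^2>0$ and $B\cdot M_1>0$. Write its Zariski decomposition [La, Theorem 2.3.19] as $B=B_0+\sum a_jC_j$. Here $B_0$ is nef, $a_j>0$, $B_0\cdot C_j=0$, and the matrix $(C_j\cdot C_k)$ is negative definite.

The divisor $B_0+\theta L$ is the sum of an ample divisor and an effective exceptional one. So the hypothesis forces $P$ to lie on some $C_j$, say $C_0$. This curve is not contracted by $\pi$. It is not a fibre either, since the fibres through $P$ miss $Z$ and have square zero. Thus $C_0=\tilde C$ with $C$ dominant.

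Choose $G=C_0+\sum_{j\ne0}b_jC_j$ orthogonal to all $C_j$ with $j\ne0$. Negative definiteness gives $b_j\ge0$ and $G^2<0$. Therefore
$$G^2=G\cdot C_0\ge C_0^2,\qquad B\cdot G=a_0G^2<0,\qquad G\cdot M_i\ge c_i.$$
Now apply 4.2 and 4.1. ∎

For more than two curves we use Faltings' product theorem in the following form; see [Fa, §3] and [Ev]. The product theorem gives a proper subvariety of one factor, and its Chow form gives the polynomial $g$.

**4.4 Theorem.** *Given $\tau>0$ and finitely many blocks of variables $\xi_1,\xi_2,\dots$, there is $R$ with the following property. Let $G\ne0$ be a polynomial over $\overline{\mathbb Q}$ of degree at most $N_b$ in $\xi_b$, where $N_b\ge RN_{b+1}$. Suppose that, at an algebraic point $(\xi_b^0)$, its Taylor coefficients of order $k$ vanish whenever $|k_b|\le\tau N_b$ for all $b$. Then some $\xi_b^0$ is a zero of a polynomial $g\ne0$ with*
$$\deg g\le R,\qquad N_b\,h(g)\le R\,(h(G)+N_1).$$

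## 5 Cauchy inequalities

For a power series $F=\sum F_ls^l$ and weights $w_j\ge0$, put $\nu_w(F)=\min\{l\cdot w:F_l\ne0\}$.

**5.1 Lemma.** *If $|F|_v\le B$ on the polydisc $|s_j|_v<\rho_j$, then $|F|_v\le Be^{-\nu_w(F)}$ at those of its points where $|s_j|_v\le\rho_je^{-w_j}$ for all $j$.*

*Proof.* At a finite place, estimate each term. At an infinite place we may assume by continuity that $w_j=k_j/q$ with integers $k_j,q$. Apply Schwarz's lemma to $t\mapsto F(s_1t^{k_1},s_2t^{k_2},\dots)$ at $t=e^{-1/q}$. ∎

Fix $A\ge1$ and $d\in\mathbb Q^m_{>0}$. For each $z\in Z$ let $\Gamma_z\subset\mathbb R_{\ge0}^m$ be closed, convex and stable under addition of $\mathbb R^m_{\ge0}$. Assume that it contains the point $Ad_i$ of the $i$-th axis, for every $i$. Put $\psi_z(w)=\min_{l\in\Gamma_z}l\cdot w$. The minimum is attained at a point with all $l_i\le Ad_i$, so
$$\psi_z(w)\le Ad_iw_i,\qquad\psi_z(w-r)\ge\psi_z(w)-A\sum_i d_ir_i\quad(0\le r\le w).\tag{5.1}$$
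Let $\lambda_v(P,z)$ be the vector with entries $\lambda_v(P_i,z_i)$.

**5.2 Theorem.** *Suppose that $\delta=\max H_i/h_i\le1$. Suppose that some $g\in\mathcal V(N_0d)$ with $g(P)\ne0$ has its Taylor exponents at each $z\in Z$ in $N_0\Gamma_z$. Then, for every $S$ and all $z_v\in Z$,*
$$\sum_{v\in S}\psi_{z_v}(\lambda_v(P,z_v))\le\big(1+c\,\delta^{1/(m+1)}\big)\sum d_ih_i.$$
*The constant $c$ is effective and depends only on the embedded curves, $n$ and $A$.*

No bound on $N_0$ or on the height of $g$ is assumed.

*Proof.* On each $X_i$ fix $n+2$ charts with pairwise disjoint complements. We take their coordinates of the form $(u,1/u')$, where $u$ is the vector of homogeneous coordinates divided by a linear form $\ell$, and $u'$ is a polynomial in $u$. One of these charts contains $D_i\cup\{P_i\}$, and we work in it. For its points, $\sum_v\mu_v\log(1/\rho_v(x))\le c(1+h(x))$.

*The section.* Choose a rational $\tau$ between $\frac12\delta^{1/(m+1)}$ and $\delta^{1/(m+1)}$, and let $N$ be large and divisible. Let $\mathcal W\subset\mathcal V(N(1+\tau)d)$ consist of the sections whose exponents at each $z$ lie in $N\Gamma_z$. The excluded exponents have $l_i<NAd_i$. By 3.1 and Cauchy's inequality, $\mathcal W$ is defined by linear forms of height at most $cN\sum d_iH_i$.

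Let $\mathcal W'\subset\mathcal W$ be defined by the vanishing at $P$ of the coefficients of order $k$ with all $k_i\le N\tau d_i$. The subspace $g^{N/N_0}\mathcal V(N\tau d)$ of $\mathcal W$ meets $\mathcal W'$ only in zero. So 3.3 applies with $\alpha=(\tau/3)^m$. It gives $f\in\mathcal W\setminus\mathcal W'$ with
$$h(f)\le c\tau^{-m}N\sum d_iH_i\le c\tau N\sum d_ih_i.$$
Let $F=f(u)$, and let $\beta\ne0$ be a Taylor coefficient of $F$ at $P$ of order $k$, with $k_i\le N\tau d_i$.

*Local estimates.* On any polydisc from 3.1 which contains $P$, we have
$$|F|_v\le B_v:=\|f\|_v\prod_i\big(\kappa_v\|u(P_i)\|_v\big)^{N(1+\tau)d_i/\deg X_i}.$$
In particular, at every place,
$$|\beta|_v\le B_v\prod\rho_v(P_i)^{-k_i}.\tag{5.2}$$

Let $a\in D_i$. Since $\ell(u)=1$, we have $\|u(P_i)-u(a)\|_v\le\kappa_v\|u(P_i)\wedge u(a)\|_v$. It follows that
$$\|P_i-a\|_v\le(\kappa_v|a|_v)^ce^{-\lambda_v(P_i,a)/\mu_v}$$
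in the coordinates of the chart, as soon as the right side is less than $1$. Put $r_{v,i}=c'\mu_v\max_{a\in D_i}\log(\kappa_v|a|_v)$ with $c'$ large. Then $\sum_vr_{v,i}\le cH_i$.

Let $S'$ be the set of $v\in S$ for which all entries of $w_v=\lambda_v(P,z_v)-r_v$ are positive. For $v\in S'$, Lemma 3.1 shows that $P$ lies on the polydisc centred at $z_v$, with
$$|s_i(P)|_v\le\rho'_{v,i}:=2_v^{-1}\rho_v(z_{v,i})\,e^{-w_{v,i}/\mu_v}.$$
Apply 5.1, and then Cauchy's inequality on the polydisc of radii $\rho'_{v,i}$ around $P$. This gives
$$|\beta|_v\le B_v\,e^{-N\psi_{z_v}(w_v)/\mu_v}\prod_i(\rho'_{v,i})^{-k_i}.\tag{5.3}$$

*Conclusion.* By (2.1), $\sum_{v\in S'}\mu_v\log(1/\rho'_{v,i})\le ch_i$. Use (5.3) on $S'$ and (5.2) elsewhere. The product formula for $\beta$ gives
$$N\sum_{v\in S'}\psi_{z_v}(w_v)\le h(f)+N\sum d_i\big((1+c\tau)h_i+c\big).$$
By (5.1), the sum in the statement exceeds $\sum_{S'}\psi_{z_v}(w_v)$ by at most $c\sum d_iH_i$. Since $1\le H_i\le2\tau h_i$, the theorem follows. ∎

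For $m=1$, $d=1$ and $\Gamma=[t,\infty)$ with $t<1$, the section $g$ exists by Riemann–Roch. We obtain Liouville's inequality
$$\sum_v\lambda_v(P_i,a)\le h_i+c\sqrt{H_ih_i}\qquad(a\in D_i,\ h_i\ge H_i).\tag{5.4}$$

## 6 Proof of the main theorem

*Proof of 2.1.* Discard the places with $x_vy_v=0$. Put $\tau=\delta^{1/3}$, $I=I(P)$ and $\iota=I/h_1h_2$. By (2.1), $\sum x_v\le ch_1$ and $\sum y_v\le ch_2$, so $\iota\le c$.

Let $t=(\iota+\eta+2)/4>1$. We make one of two choices:
$$\text{(i) }\ (d_1,d_2)=((2t-1)h_2,\ h_1),\qquad\text{(ii) }\ (d_1,d_2)=(th_2,\ th_1).$$
In both cases
$$d_1h_1+d_2h_2=(\iota-R\tau/2)\,h_1h_2.\tag{6.1}$$
In case (i) we have $(2d_1d_2-I)/d_2^2=\eta h_2/h_1$. In case (ii) we have $2(2d_1d_2-I)/I=4t^2/\iota-2\ge\eta$, because $4t^2\ge\iota(\eta+2)$.

Suppose first that the $d_i,x_v,y_v$ are rational. Put $E=\sum_vE_{z_v}(x_v,y_v)$ and $B=L-E$, as in §4. By (4.1), $J=I$, so $B^2=2d_1d_2-I>0$.

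Let $\Gamma_z$ be the Minkowski sum of $\mathbb R^2_{\ge0}$ and of the segments from $(y_v,0)$ to $(0,x_v)$ with $z_v=z$. Since $d_1\ge h_2$ and $d_2\ge h_1$, these sets satisfy the assumptions of §5 with $A\le c$. Moreover
$$\psi_z(w)=\sum_{z_v=z}\min(y_vw_1,x_vw_2),\qquad\sum_v\psi_{z_v}(x_v,y_v)=I.$$
A section of $N(B+\theta L)$ satisfies $\nu_w\ge N\psi_z(w)$ at $z$ for every $w$. So its exponents at $z$ lie in $N\Gamma_z$. If it did not vanish at $P$, then 5.2 and (6.1) would give
$$\iota\le(1+c\tau)(1+\theta)(\iota-R\tau/2).$$
This is false if $R$ is a sufficiently large effective constant and $\theta$ is small.

Hence 4.3 applies. In case (i), together with 4.1, it gives a dominant curve with $\eta c_1^2h_2/h_1\le\chi_1c_1$. Since $c_1\ge1$, this proves the first half of (a), and the second is symmetric. In case (ii) it gives the curve in (b). The remaining assertions of (b) are in 4.1.

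In general, replace $x_v,y_v$ by slightly smaller rationals and $d_i$ by nearby rationals. The same argument proves (a) and (b) with any $\eta'\in(0,\eta)$ in place of $\eta$. Let $\eta'\to\eta$, using for (b) the finiteness in 4.1. ∎

*Proof of 1.1.* Put $\omega_z=\sum_{z_v=z}\varphi(v)$. Then
$$\frac{I(P)}{h_1h_2}\ge\vartheta_1\vartheta_2\sum_z\omega_z^2\ge\frac{\vartheta_1\vartheta_2}n.\tag{6.2}$$
With $R$ as in 2.1, we get $\eta\ge\epsilon/2n$ whenever $\delta\le(\epsilon/2nR)^3$. Now apply 2.1. ∎

## 7 Points on curves, and sharpness

**7.1 Lemma.** *Let $C\subset X$ be dominant, with $m$ arbitrary. Let $P$ be the image of a point $x$ of the normalization, of degree-one height $T\to\infty$. Then $h_i\sim c_iT$. There are disjoint finite sets of places $S_p$, indexed by the points $p$ above $Z$, and numbers $t_v>0$, such that*
$$\sum_{v\in S_p}t_v\sim T,\qquad\lambda_v(P_i,z_i)\ge e_i(p)\,t_v\quad(v\in S_p,\ p\text{ above }z).$$

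*Proof.* On a curve, heights attached to divisors of the same positive degree are asymptotic. This gives $h_i\sim c_iT$ and $\sum_v\lambda_v(x,p)\sim T$.

Let $S_p$ be the set of places where $t_v=\lambda_v(x,p)-\mu_v\log\kappa_v$ is positive. If the $\kappa_v$ are large enough, these sets are disjoint. The last inequality then follows from the functoriality of Weil functions, since the pull-back of $z_i$ contains $e_i(p)\,p$. ∎

*Proof of 1.2(a).* By 7.1, the numbers $\min_i\lambda_v(P_i,z_{v,i})/(\vartheta_ih_i)$ have sum at least $\Phi(C)-o(1)>1$. Take $\varphi(v)$ proportional to them. ∎

**7.2 Remark.** For $m=2$, Lemma 7.1 gives $I(P)\ge(I(C)-o(1))T^2$. Let $C$ be the graph of a map $X_1\to\mathbb P^1$ of degree $k$. Let $D_1$ contain its ramification points, and let $Z$ be the part of $C$ above $D_1$. The Hurwitz formula gives $I(C)=2k+\chi_1$. The points of $C$ therefore satisfy $\eta h_2\ge(\chi_1-o(1))h_1$, so 2.1(a) is sharp.

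Similarly, if one factor is $\mathbb P^1$, then $C^2=2c_1c_2$ for every curve. In that case no curve with $I(C)-C^2>\eta c_1c_2$ can be omitted from 2.1(b).

*Proof of 2.2.* Suppose that $\Theta>1$, and define $\omega$ as in (6.2). By (5.4), $\vartheta_i\omega^{(i)}\le1+c\delta^{1/2}<\Theta$ when $\delta$ is small. Hence $I(P)\ge2\Theta^2h_1h_2$, and 2.1 applies.

Suppose that $\Theta<1$. Choose rationals $\vartheta_i'>\vartheta_i$ and a positive rational probability vector $\omega$ such that
$$\vartheta_i'\omega^{(i)}<1,\qquad\alpha:=2-\vartheta_1'\vartheta_2'\sum\omega_z^2>0.$$
Let $q$ be large and divisible, and let $k>\chi_1/\alpha$ be a positive integer. Represent the $M_i$ by fibres, and put
$$x_z=q\omega_z\vartheta_1',\quad y_z=kq\omega_z\vartheta_2',\quad E_z=E_z(x_z,y_z),\quad B=kqM_1+qM_2-\sum E_z.$$
Then $B^2=kq^2\alpha$. The divisor $B$ is nonnegative on contracted curves. It is positive on strict transforms of fibres, since $\vartheta_i'\omega^{(i)}<1$. It is also positive on dominant curves, for otherwise 4.2 and 4.1 would give $k\alpha c_1^2\le\chi_1c_1$.

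We use Reider's theorem [Re]: if $L'$ is nef and $L'^2\ge10$, then every base point of $|K_Y+L'|$, and every pair of points it fails to separate, lies on an effective divisor $G$ with $L'\cdot G\le2$. Thus $|K_Y+4B|$ defines an injective morphism away from the contracted curves.

By Bertini's theorem, a general member is $\tilde C$ plus an effective exceptional divisor, with $C$ irreducible. We may take $C$ defined over a fixed number field containing the coordinates of the points of $Z$. Its degrees are $c_1=4q+2g_2-2$ and $c_2=4kq+2g_1-2$.

Since $E_z$ is nonpositive on contracted curves, $K_Y\cdot E_z=-\Delta\cdot E_z\ge-x_z-y_z$, and so
$$\tilde C\cdot E_z\ge4x_zy_z-x_z-y_z.$$
Multiply by $\omega_z/(x_zy_z)$ and sum over $z$. By (4.1),
$$\sum_p\min\Big(\frac{e_1(p)}{\vartheta_1'q},\frac{e_2(p)}{\vartheta_2'kq}\Big)\ge4-O(1/q),$$
uniformly in $k$. Hence $\Phi(C)>1$ for one large $q$ and all the above $k$. ∎

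## 8 Any number of curves

It remains to prove 1.2(b) and (c). Consider a sequence of $(1+\epsilon)\vartheta$-approximations $P$ with $\min h_i\to\infty$. Fix a nonprincipal ultrafilter on its index set. The words "almost all" and the symbols $O$ and $o$ refer to this ultrafilter, and we omit the index. Let $\Omega$ be the ultrapower of $\overline{\mathbb Q}$, so that $P\in X(\Omega)$.

Divide $\{1,\dots,m\}$ into *blocks*, putting $i,i'$ together when $h_i\asymp h_{i'}$. For a block $b$, let $h_b$ be one of its heights and let $P_b=(P_i)_{i\in b}$. Let $W_b$ be the smallest subvariety over $\overline{\mathbb Q}$ containing $P_b$. The irreducible variety $W=\prod W_b$ contains almost all terms and dominates each $X_i$.

For each term put $q_i=\lceil\vartheta_ih_i\rceil$ and $q=\prod q_i$. Consider the ideal which equals $(s_1^{q/q_1},\dots,s_m^{q/q_m})$ at each $z\in Z$ and is trivial elsewhere. Let $\tilde W$ be a resolution of $W$ on which it is invertible, and let $qE$ be its divisor. For a valuation $\nu$ we have
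$$\nu(E)=\max_{z\in Z}\min_i\nu(z_i)/q_i,$$
where $\nu(z_i)$ is the value of $\nu$ on a local equation of the fibre over $z_i$.

**8.1 Proposition.** *For almost all terms, no class $\sum d_iM_i-E$ with $d_i\ge0$ and $\sum d_ih_i=1$ is pseudo-effective on $\tilde W$.*

*Proof.* Suppose that such a class exists for almost all terms.

*Step 1: parameters of small height.* The elements of $\Omega$ of height $o(h_b)$ form a subfield $\Omega_b$ containing $\overline{\mathbb Q}$. Among the affine coordinates of $P_b$ choose a transcendence basis $\xi_b$ of $\Omega_b(P_b)$ over $\Omega_b$. Then choose a finite tuple $\sigma_b$ in $\Omega_b$, algebraically independent over $\overline{\mathbb Q}$, such that $P_b$ is algebraic over $\overline{\mathbb Q}(\sigma_b,\xi_b)$.

Take a smooth projective model of the field $\overline{\mathbb Q}(\sigma_b,P_b)$. We may assume that $\sigma_b$ defines a morphism to a projective space, that the maps to $X_i$, $i\in b$, are morphisms, and that the inverse image $\Delta_b$ of the $D_i$ has simple normal crossings. By generic smoothness, we can restrict it to a smooth proper family
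$$\sigma_b:Y_b\to\Sigma_b$$
over an affine open subset of affine space, such that $\Delta_b$ has relative normal crossings.

The inclusion of the function field in $\Omega$ gives a sequence $\tilde P_b\in Y_b(\overline{\mathbb Q})$ above $P_b$. Any given nonempty open set contains almost all its terms. The value of any given rational function at $\tilde P_b$ has height $O(h_b)$, while $a_b=\sigma_b(\tilde P_b)$ has height $o(h_b)$.

Cover $Y_b$ by finitely many charts $(U_b,(\sigma_b,y))$ in which each component of $\Delta_b$ meeting $U_b$ is defined by one of the $y_j$. We also require, for each $i\in b$, that some homogeneous coordinate of $X_i$ does not vanish on $U_b$. The ratios of the others to it are included among the coordinates of $U_b$. A section $f$ then defines a function $F^U$ on each product chart $U$ of $Y=\prod Y_b$.

For each place $v$ we can choose a chart containing $\tilde P_b$ in which $|\tilde P_b|_v\le(\kappa_v|a_b|_v)^c$, with $|a_b|_v$ computed in an affine embedding of $\Sigma_b$. Indeed, in the projective model the complements of the charts intersect in the inverse image of the complement of $\Sigma_b$. The claim follows by comparing their Weil functions [Si, Theorem 2.1]. Let $\rho_{v,b}$ be the radius given by 3.1 in the chosen chart. Then
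$$\sum_v\mu_v\log(1/\rho_{v,b})=o(h_b).\tag{8.1}$$

*Step 2: a small section.* Increase the $d_i$ to positive rationals with $\sum d_ih_i\le1+\epsilon/2$, and put $L=\sum d_iM_i$. We can arrange that $(1-\theta)L-E$ is pseudo-effective, with $\theta>0$ depending only on $\epsilon$. Then $\operatorname{vol}(L-E)\ge\theta^m\operatorname{vol}(L)$ on $\tilde W$.

For each term take $N$ sufficiently large and divisible, and put $N_b=\lceil N/h_b\rceil$. Let $\mathcal V'$ be the restriction of $\mathcal V(Nd)$ to $W$, with a basis of monomials. Its dimension is asymptotic to $h^0(\tilde W,NL)$ as $N\to\infty$. So its intersection with $H^0(\tilde W,N(L-E))$ has dimension at least $\frac12\theta^m\dim\mathcal V'$.

The elements of this intersection satisfy
$$\nu_w(F^U)\ge N\nu_w(E)\tag{8.2}$$
at every point of every chart, for all weights $w$ on the étale coordinates centred there. Let $\mathcal W\subset\mathcal V'$ be the subspace defined by (8.2).

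The right side of (8.2) depends only on the weights of the equations of the $\Delta_b$. When the other weights are zero, $\nu_w$ depends only on the stratum containing the point. So it suffices to impose (8.2) at one fixed algebraic point of each stratum, and it then holds at all $v$-adic points too. At each of these finitely many points, it says that certain Taylor coefficients vanish.

Only exponents with $|l_b|=O(N_b)$ are needed. Indeed, if (8.2) fails, it fails for some $w$ with positive, rationally independent entries. The exponent of least weight in $F^U$ is then one of the forbidden ones. It is bounded, entry by entry, by the exponent of least weight in the polynomial $G$ of 3.2.

Thus $\mathcal W$ is defined by linear forms of height $O(\sum N_b)=o(N)$. By 3.3 it contains some $f\ne0$ with $h(f)=o(N)$.

*Step 3: a nonzero coefficient.* Take a product chart $U^0$ with étale coordinates $(\sigma,\xi)$, contained in all the previous product charts. Shrink it so that all the $y_j$ are invertible. Include among its coordinates the $y_j^{\pm1}$, and the vectors $u$ of homogeneous coordinates of the $X_i$ divided by a nonvanishing one. Put $F=f(u)$. This function is nonzero, because $Y$ dominates $W$.

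By 3.2, $F$ divides a polynomial $G(\sigma,\xi)\ne0$ of degrees $O(N_b)$ and height $o(N)$. Expand both at $\tilde P$ in powers of $\sigma-a$. Let $(\sigma-a)^lF_l(\xi)$ and $(\sigma-a)^{l'}G_{l'}(\xi)$ be the lexicographically first nonzero terms. Then $l\le l'$ entry by entry, so $|l_b|=O(N_b)$. Moreover the power series $F_l$ divides the polynomial $G_{l'}$, and
$$h(G_{l'})\le h(G)+O\Big(\sum N_b(1+h(a_b))\Big)=o(N).$$

Fix $\tau>0$, and apply 4.4 to $G_{l'}$, with the blocks ordered by increasing height. The ratios of consecutive $N_b$ tend to infinity. The conclusion of 4.4 would give a polynomial of bounded degree and height $o(h_b)$ vanishing at $\xi_b(\tilde P_b)$. This is impossible for almost all terms, because $\xi_b$ is algebraically independent over $\Omega_b$.

So $G_{l'}$, and therefore $F_l$, has a nonzero Taylor coefficient of some order $k$ with $|k_b|\le\tau N_b$. Let $\beta$ be this coefficient of $F_l$.

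*Step 4: local estimates.* Fix a place $v$, and let $U$ be the product of the charts chosen in Step 1. On the polydisc of radii $\rho_{v,b}$ around $\tilde P$,
$$|F^U|_v\le B_v:=\|f\|_v\prod_b\rho_{v,b}^{-cN_b}.$$
For a coordinate $y_j$ belonging to the block $b$, put
$$w_j=\log^+\frac{\rho_{v,b}}{2_v^2\,|y_j(\tilde P)|_v}.$$
Give the coordinates $\sigma$ weight zero. Move the centre to $y_j=0$ for those $j$ with $w_j>0$, and divide the radii by $2_v$. By (8.2) and 5.1, $|F^U|_v\le B_ve^{-N\nu_w(E)}$ on the part of the new polydisc where $|y_j|_v\le2_v|y_j(\tilde P)|_v$ for these $j$.

On this part, $\sigma_b$ still ranges over a polydisc of radius $\rho_{v,b}/2_v$. Since $|l_b|=O(N_b)$, Cauchy's inequality gives the same bound, with a larger $c$, for the coefficient $F^U_l(y)$ of $(\sigma-a)^l$.

The lexicographically first term in $\sigma-a$ defines a function on the fibre $\sigma=a$ which does not depend on the complementary coordinates. Hence $F_l(\xi)$ equals $F_l^U(y(\xi))$ times the transition factor $F/F^U$.

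Let $\rho^0_{v,b}$ be the radius given by 3.1 in $U^0_b$. Put $\rho'_{v,b}=2_v^{-2}\rho_{v,b}(\rho^0_{v,b})^2$, so that $\sum_v\mu_v\log(1/\rho'_{v,b})=O(h_b)$. By 3.1, $y(\xi)$ stays in the region just described when $\xi$ ranges over the polydisc of radii $\rho'_{v,b}$. A second application of Cauchy's inequality gives
$$|\beta|_v\le B_v\,e^{-N\nu_w(E)}\prod_b(\rho'_{v,b})^{-|k_b|}\prod_i\big(\kappa_v\|u(P_i)\|_v\big)^{Nd_i/\deg X_i}.\tag{8.3}$$

On $U$, the fibre over $z_i$ is defined by a monomial in the $y_j$. This monomial belongs to the ideal generated by the entries of $x_i\wedge z_i$, where $x_i$ is the coordinate vector of $X_i$ on $U$. Consequently, for $i\in b$,
$$\mu_v\nu_w(z_i)\ge\lambda_v(P_i,z_i)-c\mu_v\log(1/\rho_{v,b}).$$
Let $v$ vary, and $w$ with it. By (8.1),
$$\sum_v\mu_v\nu_w(E)\ge\sum_{v\in S}\min_i\frac{\lambda_v(P_i,z_{v,i})}{q_i}-o(1)\ge1+\epsilon-o(1).$$
By (8.1) again, $\sum\mu_v\log B_v=o(N)$. So (8.3) and the product formula give
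$$1+\epsilon\le\sum d_ih_i+O(\tau)+o(1)\le1+\epsilon/2+O(\tau)+o(1).$$
The implied constant does not depend on $\tau$. This is a contradiction for small $\tau$. ∎

*Proof of 1.2(b).* Suppose that (b) fails, and take the sequence outside $\mathcal E(\vartheta)$. Fix a term which lies in $W$ and satisfies 8.1. By compactness, for some $\theta\in(0,1)$ the convex hull of the classes $M_i/h_i-\theta E$ misses the pseudo-effective cone of $\tilde W$.

Let $A$ be ample on $\tilde W$. The set of $t\in\mathbb R^m_{\ge0}$ for which
$$A+\sum t_i(M_i/h_i-\theta E)$$
is pseudo-effective is then compact. So the volume of these classes attains its maximum, at a big class $D$.

We now argue as in [LX]. Put $r=\dim W$. By [BFJ, Theorem A], the volume is differentiable at $D$, with differential $r\gamma$, where $\gamma=\langle D^{r-1}\rangle$ is the positive intersection product. By its definition, $\gamma$ is a limit of positive multiples of classes of general complete intersection curves on smooth birational models of $\tilde W$.

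We have $\gamma\cdot M_i>0$, since $D$ is big and $M_i$ is nef and nonzero. Maximality gives $\gamma\cdot M_i\le\theta h_i\,\gamma\cdot E$. So there is a family of irreducible curves $C$, with dense union in $W$, such that $0<c_i<h_i\,C\cdot E$ for all $i$. For these curves
$$C\cdot E=\sum_p\min_i\frac{e_i(p)}{q_i}\le\sum_p\min_i\frac{e_i(p)}{\vartheta_ih_i}<(C\cdot E)\,\Phi(C).$$
They are therefore $\vartheta$-exceptional. Hence $W\subset\mathcal E(\vartheta)$, contrary to the choice of the sequence. ∎

*Proof of 1.2(c).* Suppose that $nV(\vartheta')<1$ and $\mathcal E(\vartheta')=X$. Write $\vartheta'=(1+\epsilon)\vartheta$, with $\epsilon>0$ so small that $nV(\vartheta)<1$.

There are only countably many closed subsets of $X$ over $\overline{\mathbb Q}$. So (a) gives a sequence of $\vartheta'$-approximations, with $\min h_i\to\infty$, which eventually leaves every proper one. For this sequence $W=X$.

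Choose $\alpha_i>0$ of sum $1$ for which the volume in the definition of $V(\vartheta)$ is less than $1/n$. Let $d_i$ be rationals close to $\alpha_i/h_i$. Require of $f\in\mathcal V(Nd)$ that its exponents at each $z\in Z$ satisfy $\sum q_il_i\ge N$.

Use bases with distinct orders of vanishing at the $z_i$. The number of conditions at $z$ is then at most the number of integer points with $0\le l_i\le Nd_i$ and $\sum\vartheta_ih_il_i<N$. For large $N$ this is less than $\dim\mathcal V(Nd)/n$. So a nonzero $f$ exists, and it is a section of $N(\sum d_iM_i-E)$.

Letting $d_i\to\alpha_i/h_i$, we find that $\sum(\alpha_i/h_i)M_i-E$ is pseudo-effective for every term. This contradicts 8.1. ∎

## References

[B] Bombieri, E. *On the Thue–Siegel–Dyson theorem.* Acta Math. 148 (1982), 255–296.

[BG] Bombieri, E., Gubler, W. *Heights in Diophantine Geometry.* Cambridge University Press, 2006.

[BFJ] Boucksom, S., Favre, C., Jonsson, M. *Differentiability of volumes of divisors and a problem of Teissier.* J. Algebraic Geom. 18 (2009), 279–308.

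[Dy] Dyson, F. J. *The approximation to algebraic numbers by rationals.* Acta Math. 79 (1947), 225–240.

[Ev] Evertse, J.-H. *An explicit version of Faltings' product theorem and an improvement of Roth's lemma.* Acta Arith. 73 (1995), 215–248.

[Fa] Faltings, G. *Diophantine approximation on abelian varieties.* Ann. of Math. 133 (1991), 549–576.

[Ga] Gasbarri, C. *Dyson's theorem for curves.* arXiv:0811.3192.

[GP] Garcia-Fritz, N., Pasten, H. *A criterion for non-density of integral points.* arXiv:2311.17701.

[La] Lazarsfeld, R. *Positivity in Algebraic Geometry I.* Springer, 2004.

[LX] Lehmann, B., Xiao, J. *Positivity functions for curves on algebraic varieties.* Algebra Number Theory 13 (2019), 1243–1279.

[Ma] Maculan, M. *Geometric Invariant Theory and Roth's Theorem.* arXiv:1305.0926.

[MR] McKinnon, D., Roth, M. *An analogue of Liouville's Theorem and an application to cubic surfaces.* arXiv:1306.2977.

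[Ni] Nickel, M. *Local positivity and effective Diophantine approximation.* arXiv:2005.06531.

[OA] OpenAI. *Vojta's conjecture and strong Bombieri–Lang.* Preprint, December 2026.

[Re] Reider, I. *Vector bundles of rank 2 and linear systems on algebraic surfaces.* Ann. of Math. 127 (1988), 309–316.

[RR] Robinson, A., Roquette, P. *On the finiteness theorem of Siegel and Mahler concerning diophantine equations.* J. Number Theory 7 (1975), 121–176.

[Si] Silverman, J. H. *Arithmetic distance functions and height functions in Diophantine geometry.* Math. Ann. 279 (1987), 193–216.

[Sz] Szachniewicz, M. *Existential closedness of $\overline{\mathbb Q}$ as a globally valued field via Arakelov geometry.* arXiv:2306.06275.

[Vi] Viola, C. *On Dyson's lemma.* Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 12 (1985), 105–135.

[Vo] Vojta, P. *Dyson's lemma for products of two curves of arbitrary genus.* Invent. Math. 98 (1989), 107–113.
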